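\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Random-cluster dynamics on bounded-degree graphs]{Random-cluster dynamics on bounded-degree graphs\\ in tree uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
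We prove that the random-cluster Glauber dynamics has mixing time $\Theta(m\log m)$ on every graph with $m$ edges and maximum degree at most $\Delta$, for all $p$ below the tree uniqueness threshold $p_u(q,\Delta)$, provided that $q\ge 10^5$, or that $q>2$ and $\Delta\ge\Delta_0(q)$. This covers all but finitely many integer pairs $q,\Delta\ge3$. For the remaining parameters we obtain the same bound on all graphs with few short cycles. Blanca and Gheissari had proved the bound for random regular graphs, and rapid mixing on general graphs was conjectured.

The same estimates give a polynomial-time sampler for the ferromagnetic Potts model up to $1-\epsilon$ times its $\#$BIS-hardness threshold, once either $q$ or $\Delta$ is large. The proof combines a Griffiths-type inequality, which carries the tree recursion over to graphs with cycles, with a finite-volume criterion for optimal mixing that does not require strong spatial mixing.
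\end{abstract}
\maketitle

\section{Introduction}
Let $G=(V,E)$ be a finite simple graph with $n$ vertices and $m$ edges. For $p\in(0,1)$ and $q\ge1$, the random-cluster measure weights a set $\omega\subseteq E$ of open edges by
\[
\pi_G(\omega)\propto p^{|\omega|}(1-p)^{m-|\omega|}q^{c(\omega)},
\]
where $c(\omega)$ counts the clusters, that is, the components of $(V,\omega)$. When $q$ is an integer, colouring the clusters independently and uniformly produces the ferromagnetic $q$-state Potts model at inverse temperature $\beta=-\log(1-p)$; see~\cite{Grimmett}.

The \emph{FK-dynamics} is the Glauber dynamics for $\pi_G$. One step selects a uniformly random edge and resamples it. The edge becomes open with probability $p$ if its endpoints are joined by other open edges, and with probability $\hat p=p/(p+q(1-p))$ if they are not. We write $\tmix(\delta)$ for the number of steps after which the chain is within total variation distance $\delta$ of $\pi_G$ from every initial state, and $\tmix=\tmix(1/4)$.

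For graphs of maximum degree $\Delta\ge3$, the benchmark is the uniqueness threshold $p_u=p_u(q,\Delta)$ of the wired $\Delta$-regular tree~\cite{Haggstrom,BGGSVY}. With $d=\Delta-1$, it is given by
\begin{equation}\label{eq:pu}
\frac{p_u}{1-p_u}=\inf_{y>1}\frac{(y-1)(y^{d}+q-1)}{y^{d}-y}.
\end{equation}
Blanca and Gheissari~\cite{BG} showed that if $p<p_u$, then with high probability a random $\Delta$-regular graph has $\tmix=\Theta(n\log n)$. Local dynamics are conjectured to mix rapidly for $p<p_u$ on \emph{all} graphs of maximum degree $\Delta$; see~\cite{BGPZ,Li} for recent statements. For $q\ge3$ this has remained open.

We prove the conjecture for the FK-dynamics, with the optimal bound, when either $q$ or $\Delta$ is large. As in~\cite{BG}, call a graph \emph{$(L,\rho)$-treelike} if each ball of radius $\rho$ induces a subgraph that becomes a tree after at most $L$ edges are deleted.

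\begin{theorem}\label{thm:main}
Fix $\Delta\ge3$, $q\ge1$ and $p<p_u(q,\Delta)$, and let $G$ have $m$ edges and maximum degree at most $\Delta$. The FK-dynamics on $G$ has $\tmix=\Theta(m\log m)$ in each of the following cases.
\begin{enumerate}[\rm(a)]
\item $q\ge10^5$, and $G$ is arbitrary.
\item $q>2$, $\Delta\ge\Delta_0(q)$, and $G$ is arbitrary. Here $\Delta_0$ is bounded on compact subsets of $(2,\infty)$.
\item $G$ is $(L,\rho)$-treelike, where $L$ is any fixed integer and $\rho=\rho(p,q,\Delta,L)$ is a constant.
\end{enumerate}
The implied constants depend only on $p,q,\Delta$, and in case {\rm(c)} on $L$.
\end{theorem}

By (a) and (b), there is an absolute constant $\Delta_0$ such that the conclusion holds on all graphs whenever $q\ge3$ and $\Delta\ge\Delta_0$. Only finitely many integer pairs $q,\Delta\ge3$ are not covered. Case (c) applies to all graphs of sufficiently large constant girth. It also contains the theorem of~\cite{BG}, since for fixed $\rho$ a random regular graph is $(1,\rho)$-treelike with high probability.

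The range of $p$ cannot be enlarged. For integer $q\ge3$, the chain is exponentially slow on random regular graphs in an interval immediately above $p_u$~\cite{COG}.

We do not prove the conjecture in full. Theorem~\ref{thm:main} says nothing about graphs with many short cycles when $q\le2$, or when $2<q<10^5$ and $\Delta<\Delta_0(q)$. In particular the case $q=\Delta=3$ remains open. We have not tried to optimize the constants.

Work after~\cite{BG} has mostly concerned random graphs. It treats unbounded degrees~\cite{BG2}, low temperatures~\cite{BGPZlow,Li}, initializations within a phase~\cite{GGS,GS}, and the Potts Glauber and Swendsen--Wang dynamics~\cite{BGPZ}. On general graphs, Mossel and Sly~\cite{MS} reached the tree threshold for the Ising model. For $q\ge3$, the known mixing bounds~\cite{BGP,BCCPSV} rest on contraction conditions that fail before the threshold is reached. One obstacle is that correlation decay under arbitrary pinnings can fail inside the uniqueness region, even on trees~\cite{BGPZ}.

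Theorem~\ref{thm:main} has the following algorithmic consequences.

\begin{corollary}\label{cor:sampling}
In each case of Theorem~\ref{thm:main}, one can sample from $\pi_G$ to accuracy $\delta$ in time $O(n\log^2n\,\log(n/\delta))$. For integer $q\ge2$ the same holds for the Potts model, and the Swendsen--Wang dynamics has mixing time $O(n^2)$.
\end{corollary}

Our equilibrium estimates remain valid beyond $p_u$. For $q>2$ let
\[
\beta_c(q,\Delta)=\log\frac{q-2}{(q-1)^{1-2/\Delta}-1}.
\]
For integer $q\ge3$ and $\beta>\beta_c$, approximating the Potts partition function on graphs of maximum degree $\Delta$ is $\#$BIS-hard~\cite{GSVY}. Algorithms approaching $\beta_c$ were known when $q$ is large in terms of $\Delta$~\cite{CDKPR,CDF}. The next result includes $q=3$.

\begin{theorem}\label{thm:beyond}
For every $\epsilon>0$ there is $N$ with the following property. Let $q\ge3$ and $\Delta\ge3$ satisfy $\max\{q,\Delta\}\ge N$, and let $\beta\le(1-\epsilon)\beta_c(q,\Delta)$. On every graph of maximum degree at most $\Delta$, the FK-dynamics started from $\emptyset$ is within total variation distance $\delta$ of $\pi_G$ after $(m/\delta)^{O(1)}$ steps.
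\end{theorem}

The usual reduction by edge deletion turns this into an FPRAS for the partition function.

\subsection*{Proof ideas}
The first ingredient transfers information from the tree to an arbitrary graph. One colour class is dominated by an Ising model in a negative field, whose tree recursion is exactly that of the random-cluster model. Comparisons of this kind go back to Alexander~\cite{Alexander}, and the Ising model we use is the rank-two approximation of Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC}. We expand it around a supersolution of the recursion and find only nonnegative terms. This adapts the loop series of Chertkov and Chernyak~\cite{CC}, whose positivity at fixed points with aligned magnetizations was observed by Sudderth, Wainwright and Willsky~\cite{SWW}. It follows that, on any graph, the bias created by a wired boundary is used up within a bounded distance.

The second ingredient is a criterion for optimal mixing. It uses censoring~\cite{PW}, the localization scheme for monotone chains of~\cite{MO,MS}, and local wired chains like those of~\cite{BG}. The new point is to censor separately for each possible long open path. This produces a linear recursion for a single disagreement probability, with no separate shattering phase.

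\subsection*{Organization of paper}
Section~\ref{sec:prelim} fixes notation and recalls standard tools. Section~\ref{sec:sketch} states the criterion and splits the upper bound into two theorems. Section~\ref{sec:ising} develops the Ising comparison, and Section~\ref{sec:witness} verifies the criterion. The upper and lower bounds of Theorem~\ref{thm:main} are completed in Sections~\ref{sec:mixing} and~\ref{sec:lower}. Theorem~\ref{thm:beyond} is proved in Section~\ref{sec:beyond}.

\section{Preliminaries}\label{sec:prelim}
All graphs have maximum degree at most $\Delta$, so a ball of radius $k$ has at most $\Delta^{k+1}$ vertices. Paths are self-avoiding, and $V(W)$ denotes the set of endpoints of an edge set $W$. We put $w=p/(1-p)=e^\beta-1$, so that $\hat p=w/(w+q)$.

\subsection{The random-cluster model}
For $\partial\subseteq V$, let $\pi_G^\partial$ be the measure obtained by wiring (identifying) the vertices of $\partial$. We use the following facts from~\cite[Chapters 3--4]{Grimmett}. These measures satisfy the FKG inequality. Given the edges outside a set $A$, the edges of $A$ follow a random-cluster measure with the induced wirings. Adding wirings increases the measure stochastically. Finally, by the update rule,
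\begin{equation}\label{eq:edge}
\pi_G^\partial(e\in\omega)=\hat p+(p-\hat p)\,\pi_G^\partial(\text{the endpoints of $e$ are joined without using $e$}),
\end{equation}
where wirings count as connections. We also need the following standard coupling.

\begin{lemma}\label{lem:coupling}
Let $A\subseteq E$ and $\eta'\subseteq\eta\subseteq E\setminus A$. Condition $\pi_G$ to equal $\eta$, respectively $\eta'$, outside $A$. These two laws have a coupling $X\supseteq Y$ in which every edge of $X\setminus Y$ lies in a cluster of $X$ containing an edge of $\eta\setminus\eta'$.
\end{lemma}
\begin{proof}
Regard the edges outside $A$ as revealed. Let $K$ be the set of vertices joined to $V(\eta\setminus\eta')$ by edges revealed so far to be open in $X$. While some unrevealed edge touches $K$, reveal it in both configurations using a common uniform variable. Monotonicity preserves $X\supseteq Y$. At the end, the edges leaving $K$ are closed in both configurations, and the revealed edges outside $K$ agree. The remaining edges therefore have the same conditional law in $X$ and $Y$, and we take them equal.
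\end{proof}

\subsection{The tree recursion}
Define
\begin{equation}\label{eq:Phi}
\Phi(h)=\log\frac{(1+w)e^h+q-1}{e^h+w+q-1},\qquad f(h)=\frac{e^h-1}{e^h+q-1}.
\end{equation}
Letting $y\downarrow1$ in~\eqref{eq:pu}, and then taking $y=e^{h/d}$, shows that for $p<p_u$,
\begin{equation}\label{eq:tree}
d\hat p<1\qquad\text{and}\qquad d\,\Phi(h)<h\quad\text{for all }h>0.
\end{equation}
Let $\tau_r$ be the probability that the root of the $d$-ary tree of depth $r$, with its leaves wired, is joined to a leaf. Then $\tau_r\to0$ when $p<p_u$~\cite{Haggstrom,BGGSVY}.

\subsection{Monotonicity and censoring}
In continuous time, each edge is updated at rate one. Let $X_t$ and $Y_t$ be the chains started from $E$ and $\emptyset$, driven by the same clocks and uniform variables. Every other chain driven in this way stays between $Y_t$ and $X_t$. For a function $F$ of the configuration, set
\[
\Gamma_t(F)=\E[F(X_t)-F(Y_t)].
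\]
For $A\subseteq E$, let $P^A_s$ be the semigroup that updates only edges of $A$. Let $\Pi_A$ be conditional expectation under $\pi_G$ given the edges outside $A$.

The censoring theorem of Peres and Winkler~\cite[Theorem 1.1]{PW} says the following. Start a monotone system from its top (or bottom) state, and delete some updates according to a schedule prescribed in advance. Then the resulting law becomes stochastically larger (or smaller), and its total variation distance to equilibrium does not decrease. Moreover, the law of $X_t$ has an increasing density with respect to $\pi_G$, and that of $Y_t$ a decreasing one~\cite{PW}. For increasing $F$ we therefore have
\begin{equation}\label{eq:censor}
\Gamma_{t+s}(F)\le\Gamma_t(P_s^AF),\qquad \Gamma_t(\Pi_AF)\le\Gamma_t(F).
\end{equation}
The second inequality is FKG applied conditionally on the edges outside $A$.

\section{Extended proof sketch}\label{sec:sketch}
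A disagreement between $X_t$ and $Y_t$ can influence a distant edge only through a long open path. We will cut such a path into well-separated pieces, and bound the probability of each piece under a wired boundary condition at a fixed distance.

For a nonempty edge set $W$ and $r\ge1$, let $\cB_r(W)$ be the subgraph formed by the edges with an endpoint at distance less than $r$ from $V(W)$. Let $\partial_rW$ be the set of vertices at distance exactly $r$ from $V(W)$. Any wiring induced on $\cB_r(W)$ from outside involves only vertices of $\partial_rW$. Put
\[
\varphi_r(W)=\pi_{\cB_r(W)}^{\partial_rW}(W\subseteq\omega).
\]

\begin{definition}\label{def:witness}
Let $R,r\ge1$. The graph $G$ is \emph{$(R,r)$-witnessed} if every vertex $x$ has a family $\cW_x$ of nonempty edge sets, each inside the ball of radius $R$ about $x$, such that:
\begin{enumerate}[(W1)]
\item every path from $x$ to a vertex at distance $R$ from $x$ contains a member of $\cW_x$;
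\item $\sum_{W\in\cW_x}|W|\,\varphi_r(W)\le\frac18\Delta^{-2r-1}$.
\end{enumerate}
\end{definition}

\noindent\textbf{Stage I.} We first verify this property, which concerns only equilibrium measures.

\begin{theorem}\label{thm:static}
In each case of Theorem~\ref{thm:main}, $G$ is $(R,r)$-witnessed for some $R$ and $r$ depending only on $p,q,\Delta$, and in case {\rm(c)} on $L$.
\end{theorem}

The radius $r$ is chosen first, large enough for the tree recursion to forget the boundary. In cases (a) and (c), the witnesses are the paths of length $R\gg r$. In case (b), a long path may crowd into a dense part of the graph, so we keep only short segments of it that are far from one another.

\medskip
\noindent\textbf{Stage II.} We then show that the property implies optimal mixing.

\begin{theorem}\label{thm:dynamic}
Let $q\ge1$, and suppose $G$ is $(R,r)$-witnessed. There is $T=T(p,q,\Delta,R,r)$ such that $\P(X_t\ne Y_t)\le2m\,2^{-t/T}$ for all $t\ge0$.
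\end{theorem}

Given a chain of witnesses, we censor all updates outside their neighbourhoods for a bounded time. For the chain to be open in $X$ but not in $Y$ afterwards, two independent things must happen. A disagreement must already be connected to these neighbourhoods, and the fresh randomness must leave every witness open. The probability of the second event is summable over chains by (W2).

\section{A wired boundary is forgotten at bounded depth}\label{sec:ising}
In this section $q>2$. Put $\bar w=w/(q-1)$ and
\[
J=\tfrac14\log\big((1+w)(1+\bar w)\big),\qquad I=\tfrac14\log\frac{1+w}{1+\bar w},\qquad H=\tfrac12\log(q-1)-\Delta I.
\]
Then $J,I>0$, and
\begin{equation}\label{eq:lambda}
\lambda:=e^{-2H}\le\frac{e^{\Delta\beta/2}}{q-1}.
\end{equation}
An \emph{Ising measure with fields $(H_v)$ and plus boundary $\partial$} is the law on $\{\pm1\}^V$ proportional to $\exp(J\sum_{uv\in E}\sigma_u\sigma_v+\sum_vH_v\sigma_v)$, conditioned on $\sigma\equiv+1$ on $\partial$. Write $\nu^\partial$ for the one with all $H_v=-H$. For a measure $\nu$ and a function $F$, we write $\nu(F)$ for the expectation.

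\subsection{Comparison with an Ising model}
Sample $\omega\sim\pi_G^\partial$. Give spin $+1$ to the clusters meeting $\partial$. Independently give each other cluster spin $+1$ with probability $1/q$, and spin $-1$ otherwise. Call the resulting spin configuration $\sigma$.

\begin{lemma}\label{lem:compare}
The law of $\sigma$ is stochastically dominated by $\nu^\partial$. Given $\sigma$, the edges with two plus endpoints are open independently with probability $p$.
\end{lemma}
\begin{proof}
A compatible pair $(\omega,\sigma)$ has weight $w^{|\omega|}(q-1)^{\#\{\text{minus clusters}\}}$, which gives the second claim.

Let $S$ be the plus set, let $E(S)$ be the set of edges inside $S$, and let $\operatorname{cyc}(\eta)$ be the number of independent cycles of an edge set $\eta$. A set $\eta\subseteq E(S^c)$ splits $S^c$ into $|S^c|-|\eta|+\operatorname{cyc}(\eta)$ clusters. Summing over $\omega$, the weight of $S$ is
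\[
(1+w)^{|E(S)|}(1+\bar w)^{|E(S^c)|}(q-1)^{|S^c|}\cdot\E\big[(q-1)^{\operatorname{cyc}(\eta\cap E(S^c))}\big],
\]
where now $\eta$ is Bernoulli percolation on $E$ with parameter $\bar w/(1+\bar w)$.

The expectation is decreasing in $S$. The factors before it define the Ising measure with fields $\deg(v)I-\frac12\log(q-1)\le-H$. The first claim follows from the FKG inequality for that measure and monotonicity in the fields.
\end{proof}

\subsection{Expansion around a supersolution}
Let $g(z)=\frac12\log\frac{\cosh(z+J)}{\cosh(z-J)}$. This function is odd and increasing, with $g(\infty)=J$.

\begin{lemma}\label{lem:positive}
Let $\nu$ be an Ising measure with real fields $(H_v)$ and plus boundary $\partial$. Set $z_{u\to v}=\infty$ for $u\in\partial$. Suppose that numbers $z_{u\to v}\in[0,\infty)$ are given for adjacent $u,v\notin\partial$, and satisfy
\begin{equation}\label{eq:super}
z_{u\to v}\ge H_u+\sum_{x\sim u,\ x\ne v}g(z_{x\to u}).
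\end{equation}
For $u\notin\partial$, put $y_u=H_u+\sum_{x\sim u}g(z_{x\to u})$ and $\mu_u=\tanh(\max\{y_u,0\})$. Then
\[
\nu\Big(\prod_{u\in A}(\mu_u-\sigma_u)\Big)\ge0\qquad\text{for every }A\subseteq V\setminus\partial.
\]
\end{lemma}
\begin{proof}
Absorbing the boundary spins into the fields, we may assume $\partial=\emptyset$. Write $\xi_u=\mu_u-\sigma_u$.

For an edge $uv$, consider the law on $(\sigma_u,\sigma_v)$ proportional to $\exp(J\sigma_u\sigma_v+z_{u\to v}\sigma_u+z_{v\to u}\sigma_v)$. Its first marginal has field $z_{u\to v}+g(z_{v\to u})$, which is at least $\max\{y_u,0\}$. So its mean is $\mu_u+a$ with $a\ge0$. Likewise the second marginal has mean $\mu_v+a'$ with $a'\ge0$. The ratio of this law to the product of its marginals is $1+c(a+\xi_u)(a'+\xi_v)$, where $c\ge0$ is the covariance divided by the product of the variances. Hence
\[
e^{J\sigma_u\sigma_v}\ \propto\ e^{g(z_{v\to u})\sigma_u+g(z_{u\to v})\sigma_v}\,\big[1+c(a+\xi_u)(a'+\xi_v)\big].
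\]
Multiplying over the edges, $\nu$ is proportional to $\prod_ue^{y_u\sigma_u}$ times the product of the brackets. If $y_u<0$, then $\xi_u=-\sigma_u$ and $e^{y_u\sigma_u}=\cosh y_u+|\sinh y_u|\,\xi_u$.

Thus the density of $\nu$ with respect to the product measure with means $(\mu_u)$ is a polynomial in $(\xi_u)$ with nonnegative coefficients. Under that product measure, for $k\ge1$,
\[
\E\,\xi_u^k=\tfrac12(1-\mu_u^2)\big[(1+\mu_u)^{k-1}+(-1)^k(1-\mu_u)^{k-1}\big]\ge0,
\]
because $\mu_u\ge0$. So every monomial has nonnegative expectation, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:forget}
If $p<p_u$, then $H>0$, and there is $r_0=r_0(p,q,\Delta)$ with the following property. Let $\nu$ be an Ising measure with plus boundary $\partial$. Suppose that $H_v\le-H$ when $\dist(v,\partial)\le r_0$, and $H_v\le0$ elsewhere. Then
\begin{equation}\label{eq:griffiths}
\nu\Big(\prod_{u\in A}(-\sigma_u)\Big)\ge0\qquad\text{whenever }\dist(A,\partial)>r_0.
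\end{equation}
If $\partial=\emptyset$ and all $H_v\le0$, then~\eqref{eq:griffiths} holds for every $A$ and every $p$.
\end{proposition}
\begin{proof}
Substitute $z=\frac12(h-\log(q-1))+I$. Since $e^{2J+2I}=1+w$ and $e^{2J-2I}=1+\bar w$, we get $\Phi(h)=2I+2g(z)$. The substitution therefore conjugates $h\mapsto d\,\Phi(h)$ to $\Psi(z)=-H+d\,g(z)$.

Let $z_*$ correspond to $h=0$. It is a fixed point of $\Psi$, and $z_*<0$ because $g(z_*)=-I$. By~\eqref{eq:tree}, $\Psi(z)<z$ for all $z>z_*$. Taking $z=0$ gives $H>0$. Also, the sequence $z_0=\infty$, $z_{j+1}=\Psi(z_j)$ decreases to $z_*$. Let $r_0$ be the first index with $z_{r_0}\le0$.

Set $z_{u\to v}=\max\{z_j,0\}$, where $j=\dist(u,\partial)$. The neighbours of $u$ are at distance at least $j-1$ from $\partial$. If $1\le j\le r_0$, the right side of~\eqref{eq:super} is therefore at most $\Psi(z_{j-1})=z_j$. If $j>r_0$, then $z_{x\to u}=0$ for all $x\sim u$, so~\eqref{eq:super} holds and $\mu_u=0$. Lemma~\ref{lem:positive} now gives~\eqref{eq:griffiths}. When $\partial=\emptyset$, take all $z_{u\to v}=0$.
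\end{proof}

\begin{corollary}\label{cor:treebound}
Suppose that $p<p_u$, or that $\partial=\emptyset$ and $H\ge0$. If $W$ is the edge set of a tree with $\dist(V(W),\partial)>r_0$, then
\[
\pi_G^\partial(W\subseteq\omega)\le q\,(p\lambda)^{|W|}.
\]
The distance condition is void when $\partial=\emptyset$.
\end{corollary}
\begin{proof}
Let $U=V(W)$, and let $\nu$ be obtained from $\nu^\partial$ by setting the fields on $U$ to zero. We have
\[
\one\{\sigma_U\equiv-1\}-\one\{\sigma_U\equiv+1\}=2^{1-|U|}\sum_{A\subseteq U,\ |A|\text{ odd}}\ \prod_{u\in A}(-\sigma_u),
\]
so~\eqref{eq:griffiths} gives $\nu(\sigma_U\equiv+1)\le\nu(\sigma_U\equiv-1)$. Restoring the fields on $U$,
\[
\nu^\partial(\sigma_U\equiv+1)\le\frac{e^{-H|U|}\,\nu(\sigma_U\equiv+1)}{e^{H|U|}\,\nu(\sigma_U\equiv-1)}\le\lambda^{|U|}\le\lambda^{|W|}.
\]
Given that $W$ is open, its cluster has spin $+1$ with probability at least $1/q$. Lemma~\ref{lem:compare} then gives $\frac1q\pi_G^\partial(W\subseteq\omega)\le p^{|W|}\nu^\partial(\sigma_U\equiv+1)$.
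\end{proof}

\section{Open witnesses are rare}\label{sec:witness}
We now prove Theorem~\ref{thm:static}. In cases (a) and (c), let $\cW_x$ consist of the paths of length $R$ starting at $x$. There are at most $\Delta d^{R-1}$ of them, and (W1) is clear. For (W2) with $R$ large, it suffices to find $r$, $C$ and $\kappa<1/d$, none depending on $R$, such that
\begin{equation}\label{eq:pathbound}
\varphi_r(W)\le C\kappa^{R}\qquad\text{for all }W\in\cW_x.
\end{equation}

\subsection{Treelike graphs}
\begin{proof}[Proof of Theorem~\ref{thm:static}, case {\rm(c)}]
Choose $r$ so that $\kappa=\hat p+q\tau_r<1/d$. We show~\eqref{eq:pathbound} with $C=q^L$ whenever $G$ is $(L,R+r)$-treelike. We then fix $R$ and set $\rho=R+r$.

Extend $W$ to a spanning tree $\mathcal T$ of $\cB_r(W)$. At most $L$ edges are left out. Summing over the state of one such edge multiplies the weight of a configuration by a factor between $1+w/q$ and $1+w$. Hence $\varphi_r(W)\le q^L\pi_{\mathcal T}^{\partial_rW}(W\subseteq\omega)$.

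Go through the edges of $W$ in order, conditioning on the earlier ones being open. Let $uv$ be the current edge, with $v$ the new vertex. Its endpoints can be joined without it only if $v$ has an open path to $\partial_rW$ in the branch of $\mathcal T$ beyond $v$. Such a path reaches depth $r$ in that branch.

Whatever the other edges are, the first $r$ levels of the branch are dominated by the $d$-ary tree of depth $r$ with its root and leaves wired together. Wiring the root changes probabilities by a factor of at most $q$. So the path exists with conditional probability at most $q\tau_r$. By~\eqref{eq:edge}, the edge $uv$ is open with conditional probability at most $\kappa$.
\end{proof}

\subsection{Large $q$}
\begin{proof}[Proof of Theorem~\ref{thm:static}, case {\rm(a)}]
With $r=r_0+1$, Corollary~\ref{cor:treebound} gives~\eqref{eq:pathbound} with $\kappa=p\lambda$. It remains to check that $dp\lambda<1$ when $q\ge10^5$ and $p<p_u$.

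If $d=2$, take $y=\sqrt{q-1}$ in~\eqref{eq:pu} to get $w<2\sqrt q$. By~\eqref{eq:lambda}, $dp\lambda\le2(1+2\sqrt q)^{3/2}/(q-1)<1$.

If $d\ge3$, take $y=(13q)^{1/d}$, which is at most $q/900$. Then~\eqref{eq:pu} gives
\[
w<(y-1)\Big(1+\frac{y+q-1}{13q-y}\Big)\le1.08\,(y-1).
\]
By Bernoulli's inequality $1+w\le y^{1.08}$, so $b:=d\beta\le1.08\log(13q)$. Using~\eqref{eq:lambda} and the fact that $\sinh(x)/x$ increases for $x>0$,
\[
dp\lambda\le\frac{2d\sinh(b/2d)\,e^{b/2}}{q-1}\le\frac{6\sinh(b/6)\,e^{b/2}}{q-1}\le\frac{3(13q)^{0.72}}{q-1}.
\]
The last expression is decreasing in $q$, and is less than $0.76$ at $q=10^5$.
\end{proof}

\subsection{Large degree}\label{sec:largedegree}
Fix $q>2$. The function $f$ in~\eqref{eq:Phi} is strictly convex on $[0,h_0]$, where $h_0=\log(q-1)$. Put
\[
x_0=f(h_0)=\frac{q-2}{2(q-1)},\qquad b_\star=\frac{h_0}{x_0}.
\]
Convexity gives
\begin{equation}\label{eq:convex}
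f(h)\le\frac h{b_\star}\quad\text{on }[0,h_0],\qquad \frac1q=f'(0)<\frac1{b_\star}<f'(h_0).
\end{equation}
In particular $h/f(h)<b_\star$ for some $h>h_0$. Taking $y=e^{h/d}$ in~\eqref{eq:pu} shows that $\Delta p_u/(1-p_u)\le h/f(h)+o(1)$ as $\Delta\to\infty$. So there is $\theta=\theta(q)\in(0,1)$ such that, for large $\Delta$, every $p<p_u$ satisfies
\begin{equation}\label{eq:theta}
\Delta w\le\theta b_\star.
\end{equation}

For the rest of this subsection we assume~\eqref{eq:theta}, and that either $p<p_u$ or $\partial=\emptyset$. In the latter case, conditions on distances to $\partial$ are void. ``Large $\Delta$'' means large in terms of $q$ and $\theta$. All choices can be made uniformly for $q$ in a compact subset of $(2,\infty)$.

We have $J\le w/2$ and $\Delta I\le\frac\Delta4(w-\bar w)=\frac12\Delta wx_0$. Hence $H\ge H_0:=\frac12(1-\theta)h_0$. Let $\ell=\lceil\sqrt\Delta\,\rceil$.

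\begin{lemma}\label{lem:meanfield}
There is $c=c(q,\theta)>0$ such that the following holds for large $\Delta$. Let $P\subseteq V$ satisfy $\dist(P,\partial)>r_0+1$, and suppose every vertex has at most $\ell+1$ neighbours in $P$. Let $s\ge0$ be an integer. If $v\notin P$ and $\dist(v,\partial)>r_0+s$, then
\[
\pi_G^{\partial\cup P}(v\leftrightarrow\partial\cup P)\le\theta^s+\frac{\zeta}{1-\theta},\qquad\text{where }\zeta=\frac{\ell+1}\Delta+e^{-c\Delta}.
\]
\end{lemma}
\begin{proof}
Let $M_s$ be the largest value of the left side over such $v$. It suffices to prove $M_{s+1}\le\theta M_s+\zeta$. Fix $v\notin P$ with $\dist(v,\partial)>r_0+s+1$, and let $\P$ refer to $\pi_G^{\partial\cup P}$.

Condition on the edges not incident to $v$. Let $k$ be the number of neighbours of $v$ that lie in $\partial\cup P$ or are joined to it by these edges. The $k$ edges from $v$ to those neighbours act as parallel edges between $v$ and the wired set, independently of the other edges at $v$. So the conditional probability of $v\leftrightarrow\partial\cup P$ is
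\[
\frac{(1+w)^k-1}{(1+w)^k-1+q}=f(\beta k).
\]
If $k\le x_0\Delta/\theta$, then $\beta k\le\theta b_\star k/\Delta\le h_0$, and~\eqref{eq:convex} gives $f(\beta k)\le\theta k/\Delta$. Since $\E k\le\ell+1+\Delta M_s$, it remains to show that
\begin{equation}\label{eq:dense}
\P(k>x_0\Delta/\theta)\le e^{-c\Delta}.
\end{equation}

Let $\mathcal N$ be the set of neighbours of $v$ outside $P$, and let $Z=\sum_{u\in\mathcal N}\sigma_u$. The measure $\nu^{\partial\cup P}$ is an Ising measure on $G-P$ with plus boundary $\partial$. Its fields equal $-H$, except at neighbours of $P$. These are at distance more than $r_0$ from $\partial$, and for large $\Delta$ their fields are at most $-H+(\ell+1)J\le-H_0/2$.

After tilting by $e^{tZ}$ with $0\le t\le H_0/2$, Proposition~\ref{prop:forget} still applies, and shows that $Z$ has nonpositive mean. So $t\mapsto\nu^{\partial\cup P}(e^{tZ})$ is nonincreasing on this interval. By Lemma~\ref{lem:compare}, $\E\,e^{H_0Z/2}\le1$.

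At least $k-\ell-1$ vertices of $\mathcal N$ are joined to $\partial\cup P$. They have spin $+1$, and the other spins have conditional mean $2/q-1$. Since $|\mathcal N|\le\Delta$,
\[
\E[Z\mid\omega]\ge(2-2/q)(k-\ell-1-x_0\Delta).
\]
Jensen's inequality gives $\E\exp\big(H_0(1-1/q)(k-\ell-1-x_0\Delta)\big)\le1$. Markov's inequality now yields~\eqref{eq:dense} for large $\Delta$.
\end{proof}

Call a collection of paths \emph{sparse} if each has length $\ell$ and any two are at distance at least $3$.

\begin{lemma}\label{lem:sparse}
There is $s=s(q,\theta)$ such that the following holds for large $\Delta$. If $W$ is the union of a sparse collection of $j$ paths and $\dist(V(W),\partial)>r_0+s+1$, then
\[
\pi_G^\partial(W\subseteq\omega)\le(8\Lambda)^{-j},\qquad\text{where }\Lambda=(\ell+1)\Delta^{\ell+4}.
\]
\end{lemma}
\begin{proof}
Go through the edges path by path, in order, conditioning on the earlier ones being open. Let $uv$ be the current edge, with $v$ the new vertex. Let $P$ consist of $u$ and the endpoints of the earlier edges. The conditional measure is dominated by $\pi_G^{\partial\cup P}$.

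No vertex is adjacent to two of the paths, so Lemma~\ref{lem:meanfield} applies. By~\eqref{eq:edge} and~\eqref{eq:theta}, the edge $uv$ is open with conditional probability at most
\[
\frac wq+w\Big(\theta^s+\frac\zeta{1-\theta}\Big)\le\frac{\theta b_\star}{\Delta}\Big(\frac1q+\theta^s+\frac\zeta{1-\theta}\Big).
\]
Since $b_\star<q$, this is at most $\theta/\Delta$ once $s$ and $\Delta$ are large. Finally, $(\theta/\Delta)^\ell\le1/(8\Lambda)$ for large $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}, case {\rm(b)}]
Let $r=r_0+s+2$ and $R=j(\ell+3)$. Let $\cW_x$ consist of the unions of sparse sequences of $j$ paths in which the first path starts at $x$ and each later one starts within distance $3$ of its predecessor. These sets lie in the ball of radius $R$ about $x$, and there are at most $\Lambda^j$ of them. By Lemma~\ref{lem:sparse}, the sum in (W2) is at most $j\ell\,8^{-j}$. So (W2) holds for large $j$.

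For (W1), take a path from $x$ to distance $R$. Select its first $\ell$ edges, jump to the last vertex of the path within distance $3$ of the selected segment, and repeat from there. After $i<j$ rounds we are within distance $i(\ell+3)$ of $x$, so at least $\ell+3$ edges remain. The remainder of the path, including its first vertex, is at distance at least $3$ from every segment selected so far. After $j$ rounds we have a member of $\cW_x$.
\end{proof}

\section{Proof of the upper bound}\label{sec:mixing}
In this section $G$ is $(R,r)$-witnessed, and constants may depend on $p,q,\Delta,R,r$. Call a vertex \emph{exposed at time $t$} if its cluster in $X_t$ contains an edge of $X_t\setminus Y_t$. Put
\[
a_t=\max_e\P(e\in X_t\setminus Y_t),\qquad c_t=\max_v\P(v\text{ is exposed at time }t),
\]
so that $a_t\le c_t$. If no vertex of $V(A)$ is exposed at time $t$, then $X_t$ and $Y_t$ agree on $A$ and induce the same wirings on it.

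\subsection{Chains of witnesses}
A \emph{chain of length $j\ge0$ from $v$} is a sequence $(x_1,W_1,\dots,x_j,W_j,x_{j+1},e_*)$ with the following properties:
\begin{itemize}
\item $x_1=v$, and for each $i\le j$ we have $W_i\in\cW_{x_i}$ and $\dist(x_{i+1},V(W_i))\le2r$;
\item the sets $V(W_i)$ are at pairwise distances at least $2r$;
\item $e_*$ is an edge with an endpoint within distance $R$ of $x_{j+1}$.
\end{itemize}
The second property makes the graphs $\cB_r(W_i)$ edge-disjoint. The \emph{support} of the chain is $U=W_1\cup\dots\cup W_j\cup\{e_*\}$, and $\one_U$ denotes the indicator of $\{U\subseteq\omega\}$. Let $D_k=k(R+2r)+R$.

\begin{lemma}\label{lem:chain}
Suppose that $e_*\in\omega$, and that $v$ is joined in $\omega$ to an endpoint $z$ of $e_*$ with $\dist(v,z)\ge D_k$. Then some chain from $v$ of length at least $k$ ends with $e_*$ and has its support in $\omega$.
\end{lemma}
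\begin{proof}
Fix an open path from $v$ to $z$, and set $x_1=v$. If the part of the path from $x_i$ onwards reaches distance $R$ from $x_i$, use (W1) to choose $W_i\in\cW_{x_i}$ inside that part. Then let $x_{i+1}$ be the last vertex of the path within distance $2r$ of $V(W_i)$.

Either $x_{i+1}=z$ and the procedure stops, or the path from $x_{i+1}$ onwards stays at distance at least $2r$ from $V(W_i)$. So the witnesses are separated as required. When the procedure stops, after $j$ witnesses, we have $\dist(x_{j+1},z)<R$. Each round moves a distance of at most $R+2r$, so $\dist(v,z)<D_j$. Hence $j\ge k$.
\end{proof}

Define
\[
\Sigma_t(k)=\max_v\sum_{\substack{\text{chains from }v\\ \text{of length at least }k}}\Gamma_t(\one_U),
\]
where $U$ is the support of the chain. Suppose $v$ is exposed. Then either an edge of $X_t\setminus Y_t$ has an endpoint within distance $D_k$ of $v$, or Lemma~\ref{lem:chain} gives a chain whose support is open in $X_t$ but not in $Y_t$. Therefore
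\begin{equation}\label{eq:c}
c_t\le\Delta^{D_k+2}a_t+\Sigma_t(k).
\end{equation}

\subsection{Bounding long and short disagreements}
\begin{lemma}\label{lem:long}
There are constants $T_1$ and $C_1$ such that $\Sigma_{t+T_1}(k)\le C_1(k+1)2^{-k}c_t$ for all $t$ and $k$.
\end{lemma}
\begin{proof}
For $W\in\cW_x$, run the dynamics on $\cB_r(W)$ with $\partial_rW$ wired, starting with all edges open. Let $\psi(W)$ be the probability that $W$ is open at time $T_1$. These graphs and the families $\cW_x$ have bounded size, so $\psi(W)\to\varphi_r(W)$ uniformly as $T_1\to\infty$. By (W2), we can fix $T_1$ so that
\begin{equation}\label{eq:psi}
\sum_{W\in\cW_x}2|W|\Delta^{2r+1}\psi(W)\le\frac12\qquad\text{for all }x.
\end{equation}

Fix a chain of length $j$ with support $U$, and let $A$ be the union of the edge sets of the $\cB_r(W_i)$. Starting from $X_t$ and $Y_t$, continue the coupled dynamics for time $T_1$, updating only edges of $A$. Call the results $X'$ and $Y'$. By~\eqref{eq:censor},
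\[
\Gamma_{t+T_1}(\one_U)\le\P(U\subseteq X',\ U\not\subseteq Y').
\]
The event on the right has two consequences.

First, some vertex of $V(A\cup\{e_*\})$ is exposed at time $t$, since otherwise $X'$ and $Y'$ would agree on $A\cup\{e_*\}$. This has probability at most $C(j+1)c_t$.

Second, for each $i$, consider the wired chain on $\cB_r(W_i)$ started at time $t$ with all edges open, and driven by the same clocks and uniform variables. It dominates $X'$ on $\cB_r(W_i)$, so $W_i$ is open in it at time $t+T_1$. These $j$ events depend on the updates of disjoint edge sets after time $t$. They are therefore independent of each other and of $(X_t,Y_t)$.

It follows that
\[
\Gamma_{t+T_1}(\one_U)\le C(j+1)\,c_t\prod_{i=1}^j\psi(W_i).
\]
Given $W_i$, there are at most $2|W_i|\Delta^{2r+1}$ choices of $x_{i+1}$. Given $x_{j+1}$, there are at most $\Delta^{R+2}$ choices of $e_*$. By~\eqref{eq:psi}, the chains of length $j$ contribute at most $C\Delta^{R+2}(j+1)2^{-j}c_t$ in total. Summing over $j\ge k$ finishes the proof.
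\end{proof}

\begin{lemma}\label{lem:short}
For every $k$ and $\epsilon>0$ there is $T_2$ such that $a_{t+T_2}\le\Sigma_t(k)+\epsilon c_t$ for all $t$.
\end{lemma}
\begin{proof}
Fix an edge $e$, let $A$ be the edge set of $\cB_{D_k}(\{e\})$, and let $F=\one_{\{e\}}$. Since $A$ has bounded size, we can choose $T_2$, independently of $G$ and $e$, so that $|P^A_{T_2}F-\Pi_AF|\le\epsilon/(2|V(A)|)$ at every configuration. Each of $P^A_{T_2}F$ and $\Pi_AF$ takes the same value at $X_t$ as at $Y_t$, unless some vertex of $V(A)$ is exposed. By~\eqref{eq:censor},
\[
\Gamma_{t+T_2}(F)\le\Gamma_t(P^A_{T_2}F)\le\Gamma_t(\Pi_AF)+\epsilon c_t.
\]

Now resample $A$ in $X_t$ and $Y_t$ using the coupling of Lemma~\ref{lem:coupling}, obtaining $\tilde X\supseteq\tilde Y$. Let $v$ be an endpoint of $e$. If $e\in\tilde X\setminus\tilde Y$, then $v$ is joined in $\tilde X$ to an edge $e_*\in\tilde X\setminus\tilde Y$ outside $A$. Both endpoints of $e_*$ are at distance at least $D_k$ from $v$. Lemma~\ref{lem:chain} and the second inequality in~\eqref{eq:censor} give
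\[
\Gamma_t(\Pi_AF)\le\sum\P(U\subseteq\tilde X,\ U\not\subseteq\tilde Y)=\sum\Gamma_t(\Pi_A\one_U)\le\Sigma_t(k),
\]
where the sums run over the chains from $v$ of length at least $k$.
\end{proof}

\subsection{Closing the recursion}
\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
Choose $k$ with $C_1(k+1)2^{-k}\le\frac16$, and put $M=\Delta^{D_k+2}$. Then choose $k'$ with $MC_1(k'+1)2^{-k'}\le\frac16$. Take $T_2$ from Lemma~\ref{lem:short} for $k'$ and $\epsilon=1/(6M)$, and set $T=T_1+T_2$.

For $t\ge T$, combining~\eqref{eq:c} with Lemmas~\ref{lem:long} and~\ref{lem:short} gives
\[
c_t\le M\Sigma_{t-T_2}(k')+\tfrac16c_{t-T_2}+\Sigma_t(k)\le\tfrac16\big(c_{t-T}+c_{t-T_2}+c_{t-T_1}\big).
\]
Thus $\sup_{u\ge t}c_u\le\frac12\sup_{u\ge t-T}c_u$, and so $c_t\le2\cdot2^{-t/T}$. The theorem follows from $\P(X_t\ne Y_t)\le ma_t\le mc_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: upper bound, and of Corollary~\ref{cor:sampling}]
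The number of updates by time $t$ is Poisson with mean $mt$. By Theorems~\ref{thm:static} and~\ref{thm:dynamic}, the discrete-time chains from all initial states have coalesced after $\lceil2mt\rceil$ steps, except with probability $2m2^{-t/T}+e^{-mt/3}$. Hence $\tmix(\delta)=O(m\log(m/\delta))$. Each step can be carried out in amortized time $O(\log^2n)$ with a dynamic connectivity structure~\cite{HLT}, which gives the sampler.

The rate of decay in Theorem~\ref{thm:dynamic} also shows that the continuous-time spectral gap is at least $(\log2)/T$; see~\cite[Chapter 12]{LP}. So the discrete-time gap is $\Omega(1/m)$. By Ullrich's comparison~\cite{Ullrich}, the gap of the Swendsen--Wang dynamics is at least a constant $c(p,q)$ times that of the FK-dynamics. Every Potts configuration has probability at least $e^{-O(n)}$, so the Swendsen--Wang mixing time is $O(n^2)$.
\end{proof}

\section{A lower bound of the same order}\label{sec:lower}
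We use the number of open edges as a distinguishing statistic, in the spirit of~\cite{DP}.

\begin{proof}[Proof of Theorem~\ref{thm:main}: lower bound]
The function $|\omega|$ has continuous-time Dirichlet form at most $m/4$. By the spectral gap bound above, its variance under $\pi_G$ is $O(m)$. Writing $\bar N$ for its mean, we see that $|\omega|$ lies within $m^{2/3}$ of $\bar N$ with probability $1-o(1)$.

Run the discrete-time chain $Y$ from $\emptyset$ for $t=\lfloor\frac14m\log m\rfloor$ steps, monotonically coupled with a stationary chain $Z$. Let $\mathcal R$ be the set of edges never selected. By the coupon collector estimate, $|\mathcal R|\ge\frac12m^{3/4}$ with probability $1-o(1)$. The configuration $Z_0$ is independent of $\mathcal R$ and dominates Bernoulli$(\hat p)$ percolation. So $|Z_0\cap\mathcal R|\ge\frac{\hat p}4m^{3/4}$ with probability $1-o(1)$.

The edges of $Z_0\cap\mathcal R$ are open in $Z_t$ and closed in $Y_t$, and $Y_t\subseteq Z_t$. Therefore $|Y_t|\le\bar N+m^{2/3}-\frac{\hat p}4m^{3/4}$ with probability $1-o(1)$. This event has $\pi_G$-probability $o(1)$, so $\tmix>t$ for large $m$.
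\end{proof}

\section{Convergence from the empty configuration beyond uniqueness}\label{sec:beyond}
We now apply the estimates of Sections~\ref{sec:ising} and~\ref{sec:largedegree} with $\partial=\emptyset$. Let $\mathcal C_v$ be the vertex set of the cluster of $v$.

\begin{lemma}\label{lem:tail}
Under the hypotheses of Theorem~\ref{thm:beyond}, with $N$ large, there are $C,c>0$ such that $\pi_G(|\mathcal C_v|>k)\le Ce^{-ck}$ for every $G$ of maximum degree at most $\Delta$ and all $v,k$.
\end{lemma}
\begin{proof}
Put $Q=q-1$. As a function of $x=2/\Delta$, the threshold $\beta_c$ vanishes at $0$ and has derivative $(\log Q)/(1-Q^{x-1})$. Hence $\Delta\beta_c\le(2\log Q)/(1-Q^{-1/3})$ for all $\Delta\ge3$. Also $\Delta\beta_c\to b_\star$ as $\Delta\to\infty$, locally uniformly in $q$.

Suppose first that $q\ge q_1$, for a large constant $q_1=q_1(\epsilon)$. Then $\Delta p\le3\log Q$, and $\lambda\le Q^{-\epsilon/2}$ by~\eqref{eq:lambda}. So $H\ge0$ and $e\Delta p\lambda\le\frac12$. At most $(e\Delta)^k$ trees with $k$ edges contain $v$. Corollary~\ref{cor:treebound} gives $\pi_G(|\mathcal C_v|>k)\le q\,2^{-k}$.

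Otherwise $q\in[3,q_1]$ and $\Delta$ is large, so~\eqref{eq:theta} holds with $\theta=1-\epsilon/2$. We build a sparse collection of open paths in the cluster of $v$. Start with an open path of length $\ell$ from $v$. If there is none, then $|\mathcal C_v|\le\Lambda$.

Suppose some vertex of $\mathcal C_v$ is at distance more than $\ell+3$ from all paths chosen so far. Follow an open path from that vertex towards $v$, stopping when it first comes to distance $3$ from them. Add its last $\ell$ edges to the collection as a new path. If this procedure ends with $j$ paths, then $|\mathcal C_v|\le j\Lambda$.

So if $|\mathcal C_v|>j\Lambda$, there is an open sparse collection of $j$ paths in which the first starts at $v$ and each later one starts within distance $3$ of an earlier one. Recording these parent relations as a rooted plane tree shows that there are at most $4^j\Lambda^j$ such collections. Lemma~\ref{lem:sparse} gives $\pi_G(|\mathcal C_v|>j\Lambda)\le2^{-j}$.
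\end{proof}

We add the edges one at a time and then compare with the true dynamics by censoring. A related combination of canonical paths, annealing and monotonicity was used on random regular graphs in~\cite{GS}.

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
List the edges as $e_1,\dots,e_m$, and let $\pi_i$ be the random-cluster measure on $(V,\{e_1,\dots,e_i\})$. Let $K_i$ be one discrete step of the FK-dynamics in which edges $e_j$ with $j>i$ are left closed. By the censoring theorem, the true chain after $mt$ steps from $\emptyset$ is at least as close to $\pi_G$ as the law $\pi_0K_1^t\cdots K_m^t$. It therefore suffices to find $t=(m/\delta)^{O(1)}$ such that $\|\pi_{i-1}K_i^t-\pi_i\|_{\mathrm{TV}}\le\delta/m$ for every $i$.

Fix $i$. The measure $\pi_{i-1}$ is $\pi_i$ conditioned on $e_i$ being closed, so it has a density $u\le1/(1-p)$ with respect to $\pi_i$. Let $\pi_i'$ be $\pi_i$ conditioned on $e_i$ being open, and let $F=K_i^{2t}u$. By reversibility,
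\[
4\|\pi_{i-1}K_i^t-\pi_i\|_{\mathrm{TV}}^2\le\Var_{\pi_i}(K_i^tu)=\pi_{i-1}(F)-\pi_i(F)\le|\pi_{i-1}(F)-\pi_i'(F)|.
\]

Couple $X\sim\pi_i'$ and $Y\sim\pi_{i-1}$ by Lemma~\ref{lem:coupling}, so that they differ only inside the cluster of $e_i$ in $X$. By Lemma~\ref{lem:tail}, this cluster has more than $k$ vertices with probability $O(e^{-ck})$. If it has at most $k$, pass from $X$ to $Y$ by closing one edge at a time.

If this sequence visits $\omega$, then $X$ arises from $\omega$ by opening edges inside a connected set of at most $k$ vertices containing $e_i$. There are $e^{O(k)}$ such configurations $X$, and each has $\pi_i'(X)\le e^{O(k)}\pi_i(\omega)$. So $\omega$ is visited with probability at most $e^{O(k)}\pi_i(\omega)$. Writing $\nabla_eF$ for the change in $F$ when $e$ is flipped,
\[
|\pi_{i-1}(F)-\pi_i'(F)|\le e^{O(k)}\sum_{j\le i}\pi_i(|\nabla_{e_j}F|)+O(e^{-ck}).
\]

By Cauchy--Schwarz, the sum is $O(m\,\mathcal E(F,F)^{1/2})$, where $\mathcal E$ is the Dirichlet form of $K_i$. The spectrum of $K_i$ lies in $[0,1]$, and $(1-x)x^{4t}\le1/t$ there, so $\mathcal E(F,F)=O(1/t)$. The right side is thus at most $e^{O(k)}m/\sqrt t+O(e^{-ck})$. Taking $k$ to be a large multiple of $\log(m/\delta)$, and then $t$ a large power of $m/\delta$, makes it at most $(\delta/m)^2$.
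\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Alexander} K.~S. Alexander. The asymmetric random cluster model and comparison of Ising and Potts models. \emph{Probab. Theory Related Fields} 120, 2001.
\bibitem{BBC} F.~Bencs, M.~Borb\'enyi and P.~Csikv\'ari. Random cluster model on regular graphs. arXiv:2205.06565.
\bibitem{BCCPSV} A.~Blanca, P.~Caputo, Z.~Chen, D.~Parisi, D.~\v Stefankovi\v c and E.~Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. arXiv:2103.07459.
\bibitem{BGGSVY} A.~Blanca, A.~Galanis, L.~A. Goldberg, D.~\v Stefankovi\v c, E.~Vigoda and K.~Yang. Sampling in uniqueness from the Potts and random-cluster models on random regular graphs. arXiv:1804.08111.
\bibitem{BG} A.~Blanca and R.~Gheissari. Random-cluster dynamics on random regular graphs in tree uniqueness. arXiv:2008.02264.
\bibitem{BG2} A.~Blanca and R.~Gheissari. Sampling from Potts on random graphs of unbounded degree via random-cluster dynamics. arXiv:2107.10246.
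\bibitem{BGPZlow} A.~Blanca, R.~Gheissari, H.~Park and X.~Zhang. Uniqueness and mixing in the low-temperature random-cluster model on trees and random graphs. arXiv:2604.20693.
\bibitem{BGPZ} A.~Blanca, R.~Gheissari, H.~Park and X.~Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059.
\bibitem{BGP} M.~Bordewich, C.~Greenhill and V.~Patel. Mixing of the Glauber dynamics for the ferromagnetic Potts model. arXiv:1305.0776.
\bibitem{CDF} C.~Carlson, E.~Davies, N.~Fraiman, A.~Kolla, A.~Potukuchi and C.~Yap. Algorithms for the ferromagnetic Potts model on expanders. \emph{FOCS}, 2022.
\bibitem{CC} M.~Chertkov and V.~Y. Chernyak. Loop series for discrete statistical models on graphs. \emph{J. Stat. Mech.}, P06009, 2006.
\bibitem{COG} A.~Coja-Oghlan, A.~Galanis, L.~A. Goldberg, J.~B. Ravelomanana, D.~\v Stefankovi\v c and E.~Vigoda. Metastability of the Potts ferromagnet on random regular graphs. arXiv:2202.05777.
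\bibitem{CDKPR} M.~Coulson, E.~Davies, A.~Kolla, V.~Patel and G.~Regts. Statistical physics approaches to Unique Games. \emph{CCC}, 2020.
\bibitem{DP} J.~Ding and Y.~Peres. Mixing time for the Ising model: a uniform lower bound for all graphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47, 2011.
\bibitem{GGS} A.~Galanis, L.~A. Goldberg and P.~Smolarova. Planting and MCMC sampling from the Potts model. arXiv:2410.14409.
\bibitem{GS} A.~Galanis and D.~\v Stefankovi\v c. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416.
\bibitem{GSVY} A.~Galanis, D.~\v Stefankovi\v c, E.~Vigoda and L.~Yang. Ferromagnetic Potts model: refined $\#$BIS-hardness and related results. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{Grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{Haggstrom} O.~H\"aggstr\"om. The random-cluster model on a homogeneous tree. \emph{Probab. Theory Related Fields} 104, 1996.
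\bibitem{HLT} J.~Holm, K.~de Lichtenberg and M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J. ACM} 48, 2001.
\bibitem{LP} D.~A. Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. AMS, 2017.
\bibitem{Li} Z.~Li. Near linear mixing of random-cluster Glauber dynamics on random regular graphs. arXiv:2611.05794.
\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region I: the attractive case. \emph{Comm. Math. Phys.} 161, 1994.
\bibitem{MS} E.~Mossel and A.~Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.} 41, 2013.
\bibitem{PW} Y.~Peres and P.~Winkler. Can extra updates delay mixing? \emph{Comm. Math. Phys.} 323, 2013.
\bibitem{SWW} E.~B. Sudderth, M.~J. Wainwright and A.~S. Willsky. Loop series and Bethe variational bounds in attractive graphical models. \emph{NIPS}, 2007.
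\bibitem{Ullrich} M.~Ullrich. Swendsen--Wang is faster than single-bond dynamics. \emph{SIAM J. Discrete Math.} 28, 2014.
\end{thebibliography}
\end{document}
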